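\documentclass[11pt]{article}

\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage{titlesec}
\usepackage{hyperref}
\titleformat*{\paragraph}{\itshape}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Crossing probabilities for planar percolation\\ under minimal symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the Russo--Seymour--Welsh theorem of K\"ohler-Schindler and Tassion holds without reflection symmetry: positive association and invariance under translations and a quarter turn suffice. We also show that the rotation cannot be removed or traded for reflections, even if short crossings are likely in every direction and over an arbitrarily wide range of scales. Among the seventeen wallpaper groups, the theorem holds for exactly those that contain a rotation of order at least three. With translation invariance alone, long crossings still follow from short crossings in all directions and at all smaller scales.
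\end{abstract}

\section*{Introduction}

Let $\P$ be a probability measure on bond percolation configurations $\omega\in\{0,1\}^{\mathbb E^2}$ of the square lattice $(\Z^2,\mathbb E^2)$. It is \emph{positively associated} if $\P[\E\cap\F]\ge\P[\E]\,\P[\F]$ whenever $\E$ and $\F$ are increasing. Write $\C(m,n)$ for the event that $[-m,m]\times[-n,n]$ has an open crossing from left to right.

K\"ohler-Schindler and Tassion \cite{KT} proved that
\[
\P[\C(\rho n,n)]\ge\psi_\rho\big(\P[\C(n,\rho n)]\big)
\]
for a universal homeomorphism $\psi_\rho$, provided that $\P$ is positively associated and invariant under translations, the $\pi/2$-rotation and the reflections of $\Z^2$. Our main result removes the reflections from this Russo--Seymour--Welsh (RSW) theorem. For $a\ge1$, define an increasing homeomorphism of $[0,1]$ by
\[
f_a(x)=\big(1-(1-x)^{1/a}\big)^a .
\]

\begin{theorem}\label{thm:main}
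There is an absolute constant $C$ with the following property. If $\P$ is positively associated and invariant under translations and the $\pi/2$-rotation, then for all $\rho\ge1$ and $n\ge1$,
\begin{equation}\label{eq:main}
\P[\C(\rho n,n)]\ge f_{C\rho}\big(\P[\C(n,\rho n)]\big).
\end{equation}
\end{theorem}

One would like to remove the rotation as well. The obvious obstruction is a model with a preferred direction, such as the parallel diagonal lines of \cite{KT}. It can be excluded by asking for short crossings in \emph{every} direction. Let $\C_\theta(m,n)$ be the crossing event for the rectangle rotated by the angle $\theta$. If we also use the smaller scales, then translations are indeed enough.

\begin{theorem}\label{thm:translation}
For every $\rho\ge1$ there is a constant $C_\rho$ such that, for every positively associated, translation-invariant $\P$ and every $n\ge2$,
\begin{equation}\label{eq:translation}
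\inf_\theta\P[\C_\theta(\rho n,n)]\ge f_{C_\rho}\Big(\inf_\theta\,\inf_{1\le m\le n}\P[\C_\theta(m,\rho m)]\Big).
\end{equation}
If $\P$ is also invariant under the reflection in one coordinate axis, then $\theta$ may be restricted to $\{0,\pi/2\}$ on the right-hand side.
\end{theorem}

The natural common strengthening of the two theorems is \eqref{eq:translation} with only $m=n$ on the right. It is false, and remains false if one allows a bounded change of scale, assumes two reflection symmetries, and asks for a long crossing in just one direction.

\begin{theorem}\label{thm:counter}
Let $\varepsilon>0$ and $\lambda\ge1$. There exist $n\ge1$ and a positively associated measure $\P$, invariant under translations and the reflections in both coordinate axes, such that for all $\theta$ and all $m\in[n,\lambda n]$,
\[
\P[\C_\theta(m,1000m)]\ge1-\varepsilon\qquad\text{and}\qquad\P[\C_\theta(1000m,m)]\le\varepsilon .
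\]
The same holds with the two diagonals in place of the coordinate axes.
\end{theorem}

\subsection*{Comments}

\paragraph{1. Which symmetries give RSW.} A group of symmetries of the square either contains the $\pi/2$-rotation, or lies in the group generated by the two axial reflections, or lies in the group generated by the two diagonal ones. Theorems~\ref{thm:main} and~\ref{thm:counter} therefore cover every case. In Section~\ref{sec:ext} we extend this classification to all periodic planar graphs, and give a finite-volume form of Theorem~\ref{thm:main}.

\paragraph{2. Chiral models.} Theorem~\ref{thm:main} applies to models that differ from their mirror image. For example, take a stationary Gaussian field on $\Z^2$ whose covariance is non-negative and invariant under the $\pi/2$-rotation, and open the edges with two positive endpoints. This model is positively associated by \cite{Pitt}. The covariance need not be reflection-invariant, nor decay.

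\paragraph{3. The homeomorphism.} The index $C\rho$ has the optimal order in $\rho$. For Bernoulli percolation with $p\to0$ and integer $\rho$, we have $\P[\C(1,\rho)]\ge p^2$ and $\P[\C(\rho,1)]=O(p^{2\rho})$, so \eqref{eq:main} fails with $f_a$ if $a<\rho$. We have not tried to optimize $C$.

\paragraph{4. Scope of the counterexample.} The measure in Theorem~\ref{thm:counter} can be made finite-range dependent, hence mixing (Remark~\ref{rem:range}). The range is much larger than $\lambda n$, however. The theorem says nothing against RSW estimates for independent percolation on lattices without symmetry.

\subsection*{Previous works}

The subject starts with the work of Russo \cite{Russo} and of Seymour and Welsh \cite{SW} on Bernoulli percolation. For independent models, less symmetry has long been known to suffice for some form of the estimate. Kesten \cite{Kesten} works with one axis of reflection, and Bollob\'as and Riordan \cite{BR10} use only the symmetry that self-duality provides. These proofs rely on independence. For dependent models, Sheffield \cite{Sheffield} obtained a qualitative statement from translation invariance and positive association alone: a unique infinite open cluster cannot coexist with a unique infinite dual one.

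RSW theory without exploration arguments was developed by Bollob\'as and Riordan \cite{BR06} and Tassion \cite{Tassion}, and led to the theorem of \cite{KT}. All three use both rotations and reflections. To our knowledge, \cite{KT} is still the most general result for positively associated measures; see \cite{Baldasso} for a recent use of it. The closest predecessor of Theorem~\ref{thm:translation} is \cite[Theorem~3]{KT}. That result needs no invariance, but assumes at all scales that small prescribed targets are connected with good probability. Passing from crossings to such connections is the step for which \cite{KT} uses reflections.

We take two ideas from \cite{KT}. The first is to run an induction over scales in which the probability obtained at the new scale does not deteriorate with that at the old one, as in their cascading property. The second is to run it for the primal and the dual model together. The functions $f_a$ also come from there. The object carried through our induction is different from their quasi-crossings, and we do not use their theorem. Our notion of catching is the blocking relation of combinatorial optimization \cite{EF}. The counterexample composes shears of rapidly increasing frequency, in the manner of Anosov and Katok \cite{AK}. Its positive association is an instance of Gaussian association for a cone order \cite{CSS}, which we prove by the interpolation method of Pitt \cite{Pitt}.

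\subsection*{Organization of the paper}

Section~\ref{sec:background} fixes notation and Section~\ref{sec:sketch} outlines the argument. Section~\ref{sec:links} develops our main tool, links. Theorems~\ref{thm:main} and~\ref{thm:translation} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:counter} in Section~\ref{sec:counter}. Section~\ref{sec:ext} treats periodic graphs and finite volume.

\section{Background and notation}\label{sec:background}

We write $|\cdot|$ for the Euclidean norm, $B_r(z)$ for the closed disc of radius $r$ around $z$, and $B_r=B_r(0)$.

\paragraph{Open and vacant curves.} Let $O\subset\R^2$ be the union of all vertices and all open edges. A \emph{curve} is a continuous map from a compact interval to $\R^2$, possibly constant, and we often identify it with its image. It is \emph{open} if it lies in $O$, and \emph{vacant} if it avoids $O$. Vacant curves take the place of dual paths. The \emph{extent} of a curve in a direction is the length of its orthogonal projection on that direction.

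\paragraph{Crossings and duality.} The event $\C_\theta(m,n)$ occurs if the image of $[-m,m]\times[-n,n]$ under the rotation by $\theta$ contains an open curve joining the images of the left and right sides. For $\theta=0$ and integer $m,n$, this is the usual event. Since $O$ meets a rectangle in finitely many segments and points, planar duality takes the following form.
\begin{itemize}
\item[(D)] A closed rectangle contains an open curve joining two given opposite sides if and only if it contains no vacant curve joining the other two.
\end{itemize}

\paragraph{Positive association.} If $\P$ is positively associated, then decreasing events are positively correlated too. Taking complements gives the \emph{square-root trick}: if a union of at most $N$ increasing events has probability at least $1-(1-p)^N$, where $p\in(0,1]$, then one of them has probability at least $p$. The same is true for decreasing events.

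\section{Sketch of proof}\label{sec:sketch}

Say that a curve \emph{catches} a family of curves if it meets every member of the family. A \emph{link} consists of two families $\Gamma$, $\Delta$ and a vector $d$ such that every member of $\Delta$ catches both $\Gamma$ and $\Gamma+d$. Suppose that each of the two families has an open member with probability at least $p$. Translates of the link by multiples of $d$ can then be glued by positive association, as in Figure~\ref{fig:link}. No information on the shape of the curves is needed.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.9]
\foreach \x in {0,3,6,9}{\draw[thick,red] (\x,-.8) .. controls (\x+.5,-.3) and (\x-.5,.3) .. (\x,.8);}
\draw[thick,blue] (-.6,.4) .. controls (1,.1) and (2,.8) .. (3.6,.4);
\draw[thick,blue] (2.4,-.4) .. controls (4,-.1) and (5,-.8) .. (6.6,-.4);
\draw[thick,blue] (5.4,.3) .. controls (7,.8) and (8,0) .. (9.6,.4);
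\node at (0,-1.15) {$\Gamma$};
\node at (3,-1.15) {$\Gamma+d$};
\node at (6,-1.15) {$\Gamma+2d$};
\node at (9,-1.15) {$\Gamma+3d$};
\node at (1.5,.85) {$\Delta$};
\node at (4.5,0) {$\Delta+d$};
\node at (7.5,.85) {$\Delta+2d$};
\end{tikzpicture}
\caption{Any choice of one member in each translate gives a connected set.}
\label{fig:link}
\end{figure}

Two links at scale $n$ with transversal vectors produce a circuit. It uses boundedly many translates of only \emph{four} families, and any choice of members will do. Hence a curve that goes from the inside to the outside must catch one of these translates.

Now consider an open curve at a larger scale $Kn$, and place such circuits around \emph{five} well-separated points on it. The curve catches five translates, and two of them belong to the same family. There are boundedly many possibilities for this pair. By the square-root trick, one pair is caught by an open curve with good probability, and this is a link at scale $Kn$. Its first family is a translate of an old one. The probability of its second family is controlled by the probability of a long open curve at scale $Kn$. Thus $p$ does not decrease from one scale to the next.

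To continue we need a second, transversal link. In Theorem~\ref{thm:translation} it comes from crossings in a second direction, and in Theorem~\ref{thm:main} from the rotation. In the latter case nothing has to be assumed about the intermediate scales: whenever long open curves are unlikely, duality provides a vacant link, and the induction goes on with the roles exchanged.

\section{Links}\label{sec:links}

In this section, $\P$ is positively associated and translation-invariant, and $p\in(0,1]$. We fix $\delta\in(0,1/64]$. The constants $M$, $K$, $N$ depend on $\delta$ only.

\subsection{Definition}

A \emph{family} is a non-empty set of curves, all lying in a common bounded set. It is \emph{$p$-open} if, with probability at least $p$, one of its members is open. This event is increasing and depends on finitely many edges. We define \emph{$p$-vacant} families in the same way. Both properties are preserved under translation by vectors of $\Z^2$.

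A \emph{link at scale $n$} is a triple $(\Gamma,\Delta,d)$, made of two families and a \emph{step} $d\in\Z^2$, such that
\begin{itemize}
\item all members of $\Gamma$, $\Gamma+d$ and $\Delta$ lie in $B_n$;
\item every member of $\Delta$ catches $\Gamma$ and $\Gamma+d$, that is, meets all their members.
\end{itemize}
In particular $|d|\le2n$. A \emph{frame at scale $n$} is a pair of links at scale $n$ whose steps satisfy
\[
|\det(d,d')|\ge\delta^2n^2/2 .
\]
A link or a frame is $p$-open, or $p$-vacant, if all its families are.

\begin{remark}\label{rem:dual}
Every statement and proof in this section remains valid when ``open'' and ``vacant'' are exchanged, together with ``increasing'' and ``decreasing''.
\end{remark}

\subsection{From frames to rectangle crossings}

Set $a=\lfloor4/\delta^2\rfloor+1$ and $M=72a$. Our first lemma is deterministic.

\begin{lemma}\label{lem:fence}
Given a frame at scale $n$, there are families $\Gamma_1,\dots,\Gamma_M$ in $B_{Mn}$, each a translate of one of its four families by a vector of $\Z^2$, with the following properties. If a curve $\gamma$ meets both $B_n$ and the complement of $B_{Mn}$, then
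\begin{itemize}
\item[(i)] $\gamma$ meets $\gamma_1\cup\dots\cup\gamma_M$ for every choice of $\gamma_j\in\Gamma_j$;
\item[(ii)] $\gamma$ catches at least one $\Gamma_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(\Gamma,\Delta,d)$ and $(\Gamma',\Delta',d')$ be the two links, and give the point $xd+yd'$ the coordinates $(x,y)$. By Cramer's rule, the coordinates of a point of $B_n$ are at most $n\cdot2n/(\delta^2n^2/2)<a$ in absolute value. Consider the families
\[
\Gamma+id\pm2ad',\quad\Delta+id\pm2ad',\quad\Gamma'+id'\pm2ad,\quad\Delta'+id'\pm2ad,
\]
for integers $|i|\le4a$. There are $8(8a+1)\le M$ of them, and we repeat some to get exactly $M$. They lie in $B_{13an}\subset B_{Mn}$.

Choose one member in each. By the definition of a link, the members chosen in $\Gamma+id+2ad'$ and $\Delta+id+2ad'$, $|i|\le4a$, have a path-connected union. This union lies in the strip $a<y<3a$, and contains points with $x<-3a$ and with $x>3a$. It therefore crosses $[-3a,3a]\times[a,3a]$ in the long direction. In the same way, the other three rectangles that make up the annulus $[-3a,3a]^2\setminus(-a,a)^2$ are crossed in the long direction. Four such crossings separate the inner square, which contains $B_n$, from the complement of the outer square. The outer square lies in $B_{12an}$, so (i) follows.

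If (ii) failed, we could choose in each $\Gamma_j$ a member disjoint from $\gamma$, contradicting (i).
\end{proof}

\begin{lemma}\label{lem:cross}
Suppose that there is a $p$-open frame at an integer scale $m\ge1$. Let $n\ge2Mm$ and $\rho\ge1$. Then any $2\rho n\times2n$ rectangle, in any position and orientation, has an open crossing in the long direction with probability at least $p^{12M\rho n/m}$.
\end{lemma}

\begin{proof}
Let $J$ be the segment joining the midpoints of the short sides, and let $Z$ be the set of points of $m\Z^2$ within distance $m$ of $J$. The discs $B_m(z)$, $z\in Z$, cover $J$. The discs $B_{m/2}(z)$ have disjoint interiors and lie in a $3\rho n\times3m$ rectangle, so $|Z|\le12\rho n/m$.

By positive association, with probability at least $p^{M|Z|}$, all the families $\Gamma_j+z$ with $j\le M$ and $z\in Z$ have an open member. Assume that this happens. A curve joining the long sides meets $J$, hence some $B_m(z)$, and it reaches distance at least $n-m>Mm$ from $z$. By Lemma~\ref{lem:fence}(i) it meets an open curve, so it is not vacant. We conclude by (D).
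\end{proof}

\subsection{Renewal property of links}

Set $K=\lceil2(M+1)/\delta\rceil$ and fix an integer $N\ge M^2(K+3)^4$. For a seminorm $\nu$ on $\R^2$, let $\LL_\nu(r,t)$ be the event that some open curve in $B_{r/2}$ contains two points $w,w'$ with $\nu(w'-w)\ge t$. The next lemma is the heart of the proof: it returns the same $p$ that it is given.

\begin{lemma}\label{lem:renew}
Suppose that there is a $p$-open frame at an integer scale $n\ge1$. Let $\nu\le|\cdot|$ be a seminorm such that
\[
\P[\LL_\nu(Kn,8\delta Kn)]\ge1-(1-p)^N .
\]
Then there is a $p$-open link at scale $Kn$ whose step satisfies $\nu(d)\ge\delta Kn$.
\end{lemma}

\begin{proof}
Let $\Gamma_1,\dots,\Gamma_M$ be given by Lemma~\ref{lem:fence}, and let $Z=n\Z^2\cap B_{Kn/2+n}$. Comparing areas as above gives $|Z|\le(K+3)^2$. Call a pair $(\Gamma,d)$ with $d\in\Z^2$ \emph{admissible} if $\nu(d)\ge\delta Kn$, and both $\Gamma$ and $\Gamma+d$ lie in $B_{Kn}$ and are of the form $\Gamma_j+z$ with $z\in Z$. Since families are bounded, $\Gamma$ and $\Gamma+d$ determine $d$. So there are at most $(M|Z|)^2\le N$ admissible pairs.

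Let $\gamma$ be a curve as in the definition of $\LL_\nu(Kn,8\delta Kn)$. We claim that it catches $\Gamma$ and $\Gamma+d$ for some admissible pair. By continuity, $\gamma$ contains points $w_0,\dots,w_4$ with $\nu(w_i-w_0)=2i\delta Kn$. Thus
\begin{equation}\label{eq:sep}
\nu(w_{i'}-w_i)\ge2\delta Kn\qquad\text{for }i\ne i'.
\end{equation}
Choose $z_i\in Z$ with $|w_i-z_i|\le n$. The curve $\gamma$ meets $B_n(z_i)$, and it leaves $B_{Mn}(z_i)$ because its diameter is at least $8\delta Kn>2Mn$. By Lemma~\ref{lem:fence}(ii), it catches $\Gamma_{j_i}+z_i$ for some $j_i$. The members of this family lie in
\begin{equation}\label{eq:near}
B_{(M+1)n}(w_i)\subset B_{\delta Kn/2}(w_i)\subset B_{Kn}.
\end{equation}

Each of these five families is a translate of one of the four families of the frame. Hence two of them, with indices $i\ne i'$, are of the form $\Gamma$ and $\Gamma+d$ with $d\in\Z^2$. If $q$ is a point on a member of $\Gamma$, then $q+d$ is a point on a member of $\Gamma+d$. So \eqref{eq:near} gives $|d-(w_{i'}-w_i)|\le\delta Kn$, and \eqref{eq:sep} gives $\nu(d)\ge\delta Kn$. This proves the claim.

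For each admissible pair, let $\Delta_{\Gamma,d}$ be the set of all curves in $B_{Kn}$ that catch $\Gamma$ and $\Gamma+d$. This set does not depend on the configuration, so the event that it has an open member is increasing. By the claim, these events cover $\LL_\nu(Kn,8\delta Kn)$. By the square-root trick, some $\Delta_{\Gamma,d}$ is $p$-open. The family $\Gamma$ is $p$-open too, as a translate of a family of the frame. Thus $(\Gamma,\Delta_{\Gamma,d},d)$ is the required link.
\end{proof}

\subsection{Switching from open to vacant links}

Let $\LL(r)=\LL_{|\cdot|}(r,r/8)$ be the event that $B_{r/2}$ contains an open curve of diameter at least $r/8$.

\begin{lemma}\label{lem:switch}
If $r\ge2$ and $\P[\LL(r)]\le1-p$, then there is a $p$-vacant link at scale $r$ with $|d|\ge r/4$.
\end{lemma}

\begin{proof}
Let $d=(\lfloor r/2\rfloor,0)$. Let $V$ be the axis-parallel square of side $r/8$ centred at $-d/2$, and let $H$ be the convex hull of $V\cup(V+d)$. Then $H$ is a rectangle of height $r/8$ inside $B_{r/2}$. Let $\Gamma$ consist of all bottom-top curves in $V$, and $\Delta$ of all left-right curves in $H$. Then $(\Gamma,\Delta,d)$ is a link. If $\Gamma$ or $\Delta$ has no vacant member, then (D) gives an open curve of diameter at least $r/8$ in $H$, and $\LL(r)$ occurs. So both families are $p$-vacant.
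\end{proof}

\section{Proofs of the crossing estimates}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

Take $\delta=1/64$ and $C=24M^2KN$. Fix $s\in(0,1)$. We show by induction that at every scale $m=K^j$, $j\ge0$,
\begin{equation}\label{eq:star}\tag{$*$}
\text{some link with $|d|\ge\delta m$ is $s^N$-open or $(1-s)^N$-vacant.}
\end{equation}

For $m=1$, consider the edge from $(0,0)$ to $(1,0)$. If it is open with probability at least $s$, let $\Delta$ consist of this edge, let $\Gamma$ consist of the point $(0,0)$, and let $d=(1,0)$. This link is $s$-open. Otherwise let $\Delta$ consist of the segment from $(\frac12,-\frac12)$ to $(\frac12,\frac12)$, let $\Gamma$ consist of its lower endpoint, and let $d=(0,1)$. This link is $(1-s)$-vacant.

Assume \eqref{eq:star} at scale $m$. The statement is unchanged when we exchange open with vacant and $s$ with $1-s$. By Remark~\ref{rem:dual}, we may therefore assume that the link is $s^N$-open. Its image under the $\pi/2$-rotation is also $s^N$-open, and the two steps have determinant $|d|^2\ge\delta^2m^2$. So we have an $s^N$-open frame at scale $m$. If
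\[
\P[\LL(Km)]\ge1-(1-s^N)^N,
\]
then Lemma~\ref{lem:renew} with $\nu=|\cdot|$ applies, since $8\delta\le1/8$, and gives an $s^N$-open link at scale $Km$. If not, then
\[
1-\P[\LL(Km)]>(1-s^N)^N\ge(1-s)^N,
\]
and Lemma~\ref{lem:switch} gives a $(1-s)^N$-vacant link at scale $Km$. In both cases $|d|\ge\delta Km$, which completes the induction.

Next we deduce that for all $n\ge1$ and $\rho\ge1$,
\begin{equation}\label{eq:alt}
\P[\C(\rho n,n)]\ge s^{C\rho}\qquad\text{or}\qquad1-\P[\C(n,\rho n)]\ge(1-s)^{C\rho}.
\end{equation}
If $n\ge2M$, choose $m=K^j$ with $2Mm\le n<2MKm$. By \eqref{eq:star} and the rotation, there is a frame at scale $m$ that is $s^N$-open or $(1-s)^N$-vacant. In the first case, Lemma~\ref{lem:cross} gives the first bound. In the second case, its vacant version gives a vacant top-bottom crossing of $[-n,n]\times[-\rho n,\rho n]$ with probability at least $(1-s)^{C\rho}$, and (D) gives the second bound.

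If $n<2M$, we argue directly. Opening at most $4\rho n\le C\rho$ edges of the horizontal axis forces $\C(\rho n,n)$. Closing the at most $3\rho n$ edges that meet $\{\frac12\}\times[-\rho n,\rho n]$ prevents $\C(n,\rho n)$. Horizontal edges are either all open with probability at least $s$ each, or all closed with probability at least $1-s$ each. So \eqref{eq:alt} follows from positive association.

Since \eqref{eq:alt} holds for every $s\in(0,1)$, we obtain
\[
\P[\C(\rho n,n)]^{1/(C\rho)}+\big(1-\P[\C(n,\rho n)]\big)^{1/(C\rho)}\ge1,
\]
which is \eqref{eq:main}.\qed

\subsection{Proof of Theorem~\ref{thm:translation}}

Take $\delta=1/(32\rho)$, so that $N\ge K\ge4\rho$. Let $x$ be the infimum on the right-hand side of \eqref{eq:translation}, restricted to $\theta\in\{0,\pi/2\}$ in the reflection-invariant case. We may assume that $x>0$. Set $p=1-(1-x)^{1/(2N)}$.

For a unit vector $e$, let $\nu_e(z)=|\langle z,e\rangle|$. We first check that for every $e$ and every $r\in[K,n]$,
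\begin{equation}\label{eq:long}
\P[\LL_{\nu_e}(r,8\delta r)]\ge1-(1-x)^{1/2}=1-(1-p)^N .
\end{equation}
Put $m=8\delta r=r/(4\rho)\in[1,n]$. The rectangle defining $\C_\theta(m,\rho m)$ lies in $B_{r/2}$. If $\theta$ is the direction of $e$, then $\C_\theta(m,\rho m)\subset\LL_{\nu_e}(r,m)$, which proves \eqref{eq:long} when all directions are allowed.

In the reflection-invariant case, suppose that the first coordinate of $e$ is at least $1/2$ in absolute value; otherwise use $\theta=\pi/2$ below. The endpoints of a curve realizing $\C_0(m,\rho m)$ differ by some vector $(2m,b)$. Those of its mirror image differ by $\pm(2m,-b)$. Since $\nu_e(2m,b)+\nu_e(2m,-b)\ge\nu_e(4m,0)\ge2m$, the event $\C_0(m,\rho m)$ is covered by $\LL_{\nu_e}(r,m)$ and its mirror image. Now \eqref{eq:long} follows from the square-root trick.

We now construct a $p$-open frame at every scale $m=K^j\le n$. The event $\C_0(1,\rho)$ requires one of at most $3\rho$ given horizontal edges to be open. By the square-root trick and translation invariance, each horizontal edge is open with probability at least $p$. The same holds for vertical edges. The single-edge links with steps $(1,0)$ and $(0,1)$ thus form a $p$-open frame at scale $1$.

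Suppose that we have a $p$-open frame at scale $m$, with $Km\le n$. By \eqref{eq:long}, Lemma~\ref{lem:renew} applies to every $\nu_e$. Applying it once gives a $p$-open link with $|d|\ge\delta Km$. Applying it again with $e\perp d$ gives a $p$-open link with $\nu_e(d')\ge\delta Km$. As $|\det(d,d')|=|d|\,\nu_e(d')$, the two form a frame at scale $Km$.

If $n\ge2M$, Lemma~\ref{lem:cross} with $2Mm\le n<2MKm$ yields, for every $\theta$,
\[
\P[\C_\theta(\rho n,n)]\ge p^{24M^2K\rho}.
\]
For $2\le n<2M$ the same bound follows by opening all edges of the closed lattice squares that meet the long axis of the rectangle. There are at most $48\rho n$ such edges. They form a connected set within distance $\sqrt2<n$ of the axis, and this set contains a crossing. The theorem follows with $C_\rho=\max\{2N,24M^2K\rho\}$.\qed

\section{Failure of RSW without a rotation}\label{sec:counter}

To prove Theorem~\ref{thm:counter}, we start from random vertical stripes, alternately open and vacant, and deform them by random shears until no part of a stripe is straight at the relevant scales. A random deformation need not preserve positive association. We make the deformation depend very weakly on a high-dimensional Gaussian vector, although it moves points a long way. A small random change in the width of all stripes is then enough to restore positive association.

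Fix $k\ge2$ with $10^{k-1}\ge\lambda$, and let $A_j=10^{k+1-j}$ for $1\le j\le k$. Let $e_j=(1,0)$ for odd $j$ and $e_j=(0,1)$ for even $j$.

\subsection{A geometric lemma}

Given continuous functions $h_j:\R\to[-A_j,A_j]$, define
\[
S_j(z)=z+h_j(\langle z,e_{j+1}\rangle)\,e_j,\qquad\Phi=S_k\circ\dots\circ S_1,\qquad u(z)=\langle\Phi^{-1}(z),e_1\rangle .
\]
The shear $S_j$ preserves the coordinate along $e_{j+1}$, and its inverse is obtained by changing the sign of $h_j$. We say that $h_j$ \emph{oscillates} if its maximum and minimum over every closed interval of length $1$ differ by at least $A_j$.

\begin{lemma}\label{lem:shear}
Assume that every $h_j$ oscillates. Let $\gamma$ be a curve such that the interval $u(\gamma)$ has length at most $1$. Then $\gamma$ is not a long crossing of any $1000w\times w$ rectangle with $1/3\le w\le10^{k-1}/3$.
\end{lemma}

\begin{proof}
Let $\gamma_0=\Phi^{-1}(\gamma)$ and $\gamma_j=S_j(\gamma_{j-1})$, so that $\gamma_k=\gamma$. Call $\gamma$ \emph{thin at stage $j$} if $\gamma_j$ has extent at most $1$ in direction $e_{j+1}$. For $j\ge1$, this is equivalent to the same condition on $\gamma_{j-1}$. By assumption, $\gamma$ is thin at stage $0$. We make two observations.

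\medskip\noindent
(a) \emph{If $\gamma$ is thin at stages $j-1$ and $j$, then $\diam\gamma<3A_j$.} Indeed, $\gamma_{j-1}$ then lies in a unit square, and $\diam\gamma\le\sqrt2+2\sum_{i\ge j}A_i<3A_j$.

\medskip\noindent
(b) \emph{If $j<k$ and $\gamma$ is thin at stage $j-1$ but not at stage $j$, then its extent in every direction exceeds $A_{j+1}/3$.} Choose a subcurve $\gamma'$ such that $\gamma'_{j-1}$ has extent exactly $1$ in direction $e_{j+1}$. Its extent in direction $e_j$ is at most $1$. Since $h_j$ oscillates, two points of $\gamma'_j$ differ by at least $A_j-1$ along $e_j$, and by at most $1$ along $e_{j+1}$. The remaining shears move each point by at most $\sum_{i>j}A_i=(A_j-10)/9$, and $1+2(A_j-10)/9\le A_j/4$. So two points of $\gamma$ differ by a vector $v$ with
\[
|\langle v,e_j\rangle|\ge3A_j/4,\qquad|\langle v,e_{j+1}\rangle|\le A_j/4 .
\]
For unit vectors $e$ with $|\langle e,e_j\rangle|\ge|\langle e,e_{j+1}\rangle|$, this gives $|\langle v,e\rangle|\ge A_j/(2\sqrt2)>A_j/3$. Moreover, $\gamma'$ is thin at stage $j$ but not at stage $j+1$, because $e_{j+2}=e_j$ and $A_j-1>1$. The same argument applied to $\gamma'$ and $j+1$ shows that the extent exceeds $A_{j+1}/3$ in the remaining directions.

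\medskip
Now suppose that $\gamma$ is a long crossing of a $1000w\times w$ rectangle. Choose $1\le i<k$ with $A_i/300\le w\le A_i/30$. Then $\diam\gamma\ge1000w>3A_i$. By (a), there is a first stage $j\in\{1,\dots,i\}$ at which $\gamma$ is not thin. By (b), the extent of $\gamma$ in every direction exceeds $A_{j+1}/3\ge A_i/30\ge w$. This is impossible for a curve inside the rectangle.
\end{proof}

\subsection{Construction of the measure}

The measure is built from three independent objects $\Pi$, $\xi$ and $X$. The parameters are chosen in the order in which they appear.

\paragraph{The stripes.} Let $I=[-10^{k+2},10^{k+2}]$, and let $\Pi$ be a Poisson process on $\R$ of intensity $1/\tau$. Let $\mathcal G_1$ be the event that every closed unit interval in $I$ contains a point of $\Pi$, and also a point at distance at least $2\tau$ from $\Pi$. Its probability tends to $1$ as $\tau\to0$. To see this, cut $I$ into pieces of length $1/2$. Each piece contains $\lfloor1/(8\tau)\rfloor$ disjoint open intervals of length $4\tau$, which are independently empty with probability $\exp(-4)$, and it suffices that each piece has an empty and a non-empty one. Fix $\tau$ so that $\mathcal G_1$ has probability at least $1-\varepsilon/3$.

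\paragraph{The width.} Let $\xi$ be a standard Gaussian variable. Fix $\sigma>0$ so that $\mathcal G_2=\{\sigma|\xi|\le\tau/2\}$ has probability at least $1-\varepsilon/3$.

\paragraph{The shears.} Let $\kappa(z)=z/\max\{1,|z|\}$ be the projection onto the unit disc, which is $1$-Lipschitz. Let $X=(X_{j,i})_{j\le k,\,i\le D_j}$ consist of independent standard Gaussian vectors in $\R^2$, and set
\[
h_j(y)=\frac{A_j}{D_j}\sum_{i=1}^{D_j}\big\langle\kappa(X_{j,i}),(\cos\alpha_{j,i}y,\sin\alpha_{j,i}y)\big\rangle .
\]
For every value of $X$, we have $|h_j|\le A_j$, and $S_j^{-1}$ is Lipschitz with constant $L_j=1+A_j\max_i|\alpha_{j,i}|$. For fixed $y$, the Cauchy--Schwarz inequality shows that $h_j(y)$ is an $A_j/\sqrt{D_j}$-Lipschitz function of $(X_{j,i})_i$ for the Euclidean norm.

We choose $D_j$ and the frequencies $\alpha_{j,i}$ for $j=1,\dots,k$ in turn. First take $D_j$ so large that
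\begin{equation}\label{eq:D}
L_1\cdots L_{j-1}\,A_j/\sqrt{D_j}\le\sigma/k
\end{equation}
and that, with probability at least $1-\varepsilon/(3k)$,
\begin{equation}\label{eq:lln}
\frac1{D_j}\sum_{i=1}^{D_j}|\kappa(X_{j,i})|\ge\frac34 .
\end{equation}
The law of large numbers allows this, since each term has mean $\int_0^1\exp(-t^2/2)\,dt\ge5/6$.

Then take the $\alpha_{j,i}$, $i\le D_j$, rationally independent. By Kronecker's theorem, the line $y\mapsto(\alpha_{j,i}y)_i$ is dense in $(\R/2\pi\Z)^{D_j}$. By compactness, a bounded piece of it is $1/4$-dense for the supremum distance, and so is every translate of that piece. After multiplying the frequencies by a large constant, every closed unit interval therefore has a $1/4$-dense image.

In each such interval there is thus a $y$ for which, for all $i$, the angle $\alpha_{j,i}y$ is within $1/4$ of the argument of $X_{j,i}$. Under \eqref{eq:lln}, this gives $h_j(y)\ge A_j(3/4-1/4)=A_j/2$. Using the opposite arguments gives a point where $h_j\le-A_j/2$. Hence the event $\mathcal G_3$ that every $h_j$ oscillates has probability at least $1-\varepsilon/3$.

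Write $u_X$ for the resulting function $u$. It is $L_1\cdots L_k$-Lipschitz on $\R^2$. Changing one shear at a time in $\Phi^{-1}=S_1^{-1}\circ\dots\circ S_k^{-1}$ and using \eqref{eq:D}, we also get that
\begin{equation}\label{eq:lip}
X\mapsto u_X(z)\text{ is $\sigma$-Lipschitz for every }z\in\R^2 .
\end{equation}

\paragraph{The configuration.} Fix an integer $n>L_1\cdots L_k/\tau$. Let $T(z)=z/(6n)$; for the diagonal version of the theorem, compose this map with the rotation by $\pi/4$. Then
\begin{equation}\label{eq:mesh}
|u_X(Tz)-u_X(Tz')|<\tau/2\qquad\text{whenever }|z-z'|\le2 .
\end{equation}
Call a vertex $v$ \emph{good} if
\[
\varphi_v:=\tau+\sigma\xi-\dist\big(u_X(Tv),\Pi\big)>0 .
\]
Open an edge when both its endpoints are good, and let $\P$ be the law of this configuration.

\subsection{Proof of Theorem~\ref{thm:counter}}

\paragraph{Invariance.} Let $g$ be a translation of $\R^2$ or a reflection in a coordinate axis. Then $g^{-1}S_jg$ is the shear with profile $y\mapsto\pm h_j(\pm y+t)$, for suitable signs and $t$. This profile arises from $h_j$ by applying a fixed orthogonal map to each $X_{j,i}$. So there are an orthogonal map $Q_g$ and an isometry $\iota_g$ of $\R$ with $u_X(gz)=\iota_g(u_{Q_gX}(z))$ for all $z$ and $X$. The triple $(Q_gX,\xi,\iota_g^{-1}\Pi)$ has the same law as $(X,\xi,\Pi)$. Since $T$ conjugates each required lattice symmetry to such a $g$, the measure $\P$ has the stated invariance.

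\paragraph{Positive association.} We use the Gaussian covariance identity (see \cite{BGH}). If $Y,Y'$ are independent standard Gaussian vectors and $F,F'$ are smooth functions with bounded gradients, then
\begin{equation}\label{eq:cov}
\Cov\big(F(Y),F'(Y)\big)=\int_0^1\mathbf E\big\langle\nabla F(Y),\nabla F'(tY+\sqrt{1-t^2}\,Y')\big\rangle\,dt .
\end{equation}
Condition on $\Pi$ and take $Y=(X,\xi)$. By \eqref{eq:lip}, $\varphi_v=\sigma\xi+H_v(X)$ with $H_v$ a $\sigma$-Lipschitz function. Let $F=\psi((\varphi_v)_v)$, where $\psi$ is a bounded, smooth, increasing function of finitely many variables with bounded gradient. Let $F'$ be another function of this kind. If the $H_v$ are smooth, then
\begin{equation}\label{eq:cone}
|\nabla_XF|\le\sigma\sum_v\partial_v\psi=\partial_\xi F
\end{equation}
everywhere, and likewise for $F'$. By the Cauchy--Schwarz inequality, $\langle\nabla F(y),\nabla F'(y')\rangle\ge0$ for all $y,y'$. So \eqref{eq:cov} gives $\Cov(F,F'\mid\Pi)\ge0$. This extends to our $H_v$, which are uniform limits of smooth $\sigma$-Lipschitz functions.

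Let $\E,\F$ be increasing events depending on finitely many edges. Their indicators are increasing Boolean functions of finitely many variables $\mathbf 1_{\varphi_v>0}$. They are bounded pointwise limits of functions $F$ as above: insert smooth increasing approximations of $\mathbf 1_{(0,\infty)}$, with values in $[0,1]$, into the multilinear extensions. Thus $\E$ and $\F$ are positively correlated given $\Pi$.

Adding points to $\Pi$ increases every $\varphi_v$, so the conditional probabilities of $\E$ and $\F$ are increasing functions of $\Pi$. Bounded increasing functions of a Poisson process are positively correlated \cite[Theorem~20.4]{LP}. Hence $\P[\E\cap\F]\ge\P[\E]\,\P[\F]$. General increasing events follow by the usual approximation by increasing cylinder events.

\paragraph{Crossings.} Assume $\mathcal G_1\cap\mathcal G_2\cap\mathcal G_3$, which has probability at least $1-\varepsilon$. Let $m\in[n,\lambda n]$. Suppose that an open or vacant curve $\gamma$ is a long crossing of a $2000m\times2m$ rectangle centred at the origin. Then $T\gamma$ is a long crossing of a $1000w\times w$ rectangle, where $w=m/(3n)\in[1/3,10^{k-1}/3]$. Since $\Phi^{-1}$ moves points by at most $\sum_jA_j$, the interval $u_X(T\gamma)$ lies in $I$.

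If $\gamma$ is open, each of its points is within distance $2$ of a good vertex. By $\mathcal G_2$ and \eqref{eq:mesh}, every point of $u_X(T\gamma)$ is then at distance less than $2\tau$ from $\Pi$.

If $\gamma$ is vacant, then every face that it visits has a closed edge on its boundary, because $\gamma$ is not contained in that face. So each point of $\gamma$ is within distance $2$ of a vertex that is not good. By $\mathcal G_2$ and \eqref{eq:mesh}, the interval $u_X(T\gamma)$ then avoids $\Pi$.

In both cases $\mathcal G_1$ forces $u_X(T\gamma)$ to have length less than $1$, contradicting Lemma~\ref{lem:shear}. So there is no open long crossing, and $\C_\theta(1000m,m)$ fails for every $\theta$. There is no vacant long crossing either, so by (D) the event $\C_\theta(m,1000m)$ occurs for every $\theta$.\qed

\begin{remark}\label{rem:range}
To get a finite range of dependence, let $\Lambda\subset\Z^2$ be a centred square box. Attach to each $w\in\Z^2$ an independent copy $(X^w,\xi^w)$ of $(X,\xi)$ and an independent Poisson process $\Pi^w$ of intensity $1/(\tau|\Lambda|)$. Define $\varphi_v$ using
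\[
|\Lambda|^{-1/2}\sum_{w\in v+\Lambda}(X^w,\xi^w)\qquad\text{and}\qquad\bigcup_{w\in v+\Lambda}\Pi^w
\]
in place of $(X,\xi)$ and $\Pi$. Invariance follows by applying $Q_g$ and $\iota_g^{-1}$ to every copy and relabelling the copies. Positive association follows as before, since \eqref{eq:cone} holds for each pair $(X^w,\xi^w)$. As $\Lambda\uparrow\Z^2$, the field $(\varphi_v)$ converges in law on finite sets to the original one, whose marginals have no atoms. So the law of the configuration in any fixed box converges to its law under $\P$.
\end{remark}

\section{Extensions}\label{sec:ext}

\subsection{Periodic planar graphs}

Let $W$ be a wallpaper group, that is, a discrete group of isometries of the plane containing two independent translations. Let $G$ be a connected, $W$-invariant plane graph with polygonal edges and bounded faces, such that each bounded set meets finitely many edges. The definitions of Section~\ref{sec:background} and property (D) apply to bond percolation on $G$.

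\begin{theorem}\label{thm:periodic}
If $W$ contains a rotation of order at least $3$, then there are constants $C$ and $n_0$, depending only on $G$ and $W$, such that \eqref{eq:main} holds for every positively associated, $W$-invariant measure, all $\rho\ge1$ and all $n\ge n_0$. Otherwise, the crossing bounds of Theorem~\ref{thm:counter} hold, for any given $\varepsilon$ and $\lambda$, for some positively associated, $W$-invariant measure on $G$, with $n$ as large as we wish.
\end{theorem}

\begin{proof}
In the first case the rotation has order $3$, $4$ or $6$. After a similarity, it is centred at the origin, and the translations in $W$ form the square or the triangular lattice with shortest vector $(1,0)$. Section~\ref{sec:links} uses only three facts about the lattice of translations: it contains $(1,0)$, its points are at mutual distance at least $1$, and the unit discs around them cover the plane. So Lemmas~\ref{lem:fence}--\ref{lem:switch} hold as stated. A link with $|d|\ge\delta m$ and its rotated copy still form a frame, because the sine of the angle is at least $1/2$ in absolute value. It remains to start the induction for \eqref{eq:star}.

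Let $b$ be the number of translation classes of vertices, and let the integer $D\ge1$ bound the diameters of the edges. Take $\delta=1/(64b)$ and $m_0=32bD$, and choose $N$ also larger than the number of ordered pairs of vertices in $B_{m_0}$. If $\P[\LL(m_0)]\le1-(1-s)^N$, then Lemma~\ref{lem:switch} gives \eqref{eq:star} at scale $m_0$.

Suppose instead that $\P[\LL(m_0)]>1-(1-s)^N$. A curve realizing $\LL(m_0)$ contains $b+1$ points at mutual distance at least $4D$, each on an open edge. Adding detours along these edges gives an open curve in $B_{m_0}$ through $b+1$ vertices at mutual distance at least $2D\ge\delta m_0$. Two of them are of the form $v$ and $v+d$, with $d$ a translation vector of $W$. By the square-root trick, for some such pair the family $\Delta$ of curves in $B_{m_0}$ through $v$ and $v+d$ is $s$-open. The link $(\{v\},\Delta,d)$ then gives \eqref{eq:star} at scale $m_0$.

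The argument of Section~\ref{sec:proofmain} now runs along the scales $m_0K^j$ and proves \eqref{eq:main} for $n\ge2Mm_0$. The initial similarity only affects $n_0$, since Lemma~\ref{lem:cross} allows arbitrary rectangles.

In the second case, the linear parts of the elements of $W$ lie in a group generated by two perpendicular reflections. Rescale $G$ so that its faces have diameter at most $2$, and choose the rotation in $T$ to map the two mirrors to the coordinate axes. The proof in Section~\ref{sec:counter} then applies unchanged, for every sufficiently large $n$.
\end{proof}

We do not know whether $C$ can be chosen independently of $G$ in the first case.

\subsection{Finite-volume measures}

The reflections can also be removed from the finite-volume result \cite[Theorem~2]{KT}. Let $\Sigma$ be the group generated by the translations of $\Z^2$ and the $\pi/2$-rotation. Fix an integer $n\ge1$ and consider measures on the edges of $\Lambda=[-3n,3n]^2$. Adapting the symmetric stochastic domination of \cite{KT}, write $\P\gg\mathbb Q$ if $\P[g\E]\ge\mathbb Q[\E]$ whenever $g\in\Sigma$, the event $\E$ is increasing, and both $\E$ and $g\E$ depend only on edges of $\Lambda$.

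\begin{theorem}
If $\P^+\gg\P\gg\P^-$ are positively associated, then, with $C$ as in Theorem~\ref{thm:main},
\[
\P^+[\C(2n,n)]\ge f_{2C}\big(\P^-[\C(n,2n)]\big).
\]
\end{theorem}

\begin{proof}
Call a family $p$-open if \emph{some image of it under $\Sigma$} lies in $\Lambda$ and has an open member with $\P$-probability at least $p$. Redefine $p$-vacant families in the same way. Lemmas~\ref{lem:renew} and~\ref{lem:switch} and the proof of \eqref{eq:star} use invariance only to know that these two properties are preserved by $\Sigma$, which now holds by definition. So \eqref{eq:star} holds at all scales $K^j\le n$.

For $\rho=2$, all the families used in Lemma~\ref{lem:cross} lie in $\Lambda$. Each of them has an open member with $\P^+$-probability at least $p$ if it is $p$-open, and a vacant member with $\P^-$-probability at least $p$ if it is $p$-vacant. For $n\ge2M$, this proves \eqref{eq:alt} with $\P^+$ in the first bound and $\P^-$ in the second. For $n<2M$, the direct argument applies after comparing each edge with one fixed edge under $\P$. We conclude as in Section~\ref{sec:proofmain}.
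\end{proof}

\end{document}
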